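\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Milnor conjecture fails for K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every sufficiently large complex dimension $n$ we construct a complete K\"ahler manifold of positive Ricci curvature whose fundamental group is the additive group of rational numbers. The manifold is Stein, and its universal covering is biholomorphic to $\CC^n$. In particular, the Milnor conjecture is false for K\"ahler manifolds.

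\medskip
{\em Key words}: K\"ahler metric, Ricci curvature, fundamental group, Stein manifold.

{\em Mathematics Subject Classification 2020}: 53C55, 53C21.
\end{abstract}

\section{Introduction}

In 1968 Milnor \cite{Mi} studied the fundamental group of a complete manifold with $\mathrm{Ric}\ge0$. He proved that its finitely generated subgroups have polynomial growth of degree at most the dimension, and he proposed the following statement.

\medskip
\noindent{\bf Milnor conjecture.} If $M$ is complete and $\mathrm{Ric}\ge 0$, then $\pi_1(M)$ is finitely generated.
\medskip

It is true in dimension three \cite{Liu}, for Euclidean volume growth \cite{Li,An}, and for small linear diameter growth \cite{So}. Bolotov \cite{Bo} treated the leaves of codimension one foliations of closed manifolds in which all leaves have $\mathrm{Ric}\geq0$. In general the conjecture is false. Bru\`e, Naber and Semola \cite{BNS7,BNS6} found counterexamples in dimensions seven and six, and Wu and Yan \cite{WY} found them in dimensions four and five. The groups in these examples are subgroups of $\QQ/\ZZ$.

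It remains to understand which geometric structures force finite generation, and a K\"ahler structure is a natural candidate. The counterexamples above are assembled from warped products and gluings along real hypersurfaces, operations which do not preserve the K\"ahler condition. Moreover, positive curvature restricts the fundamental group more severely in the K\"ahler case. A closed K\"ahler manifold with $\mathrm{Ric}>0$ is simply connected \cite{Ko}. A complete one with positive bisectional curvature has finite fundamental group \cite{DPS}; see also the uniformization theorem of \cite{OA}. Under a Ricci condition alone, examples of infinite topological type are known: the Ricci-flat surfaces of \cite{AKL} have $b_2=\infty$, and the recent Ricci-positive threefold of Liu and Zhu \cite{LZ} has $b_3=\infty$. To our knowledge, the question of finite generation of $\pi_1$ has remained open. We answer it negatively.

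\medskip
\noindent{\bf Main theorem.} {\it There is $n_0$ such that for every $n\ge n_0$ the space $\CC^n$ carries a complete K\"ahler metric of positive Ricci curvature and a free, properly discontinuous action of the discrete group $(\QQ,+)$ by holomorphic isometries, with Stein quotient. In particular, $M=\CC^n/\QQ$ is a complete K\"ahler manifold with $\mathrm{Ric}>0$ whose fundamental group is not finitely generated.}

\begin{rem}
Yau conjectured that a complete K\"ahler manifold with $\mathrm{Ric}>0$ is Zariski open in a compact K\"ahler manifold. This was disproved in \cite{LZ} by means of $b_3=\infty$. Our manifold is a $K(\QQ,1)$, so it has the rational homology of a circle. Zariski open subsets of compact complex manifolds have finitely generated fundamental groups. Hence Yau's conjecture fails even for Stein manifolds with finite Betti numbers.
\end{rem}

\begin{rem}
The number $n_0$ is determined by the constant in Proposition \ref{model}, which we do not compute. We obtain no result in low dimensions or for Ricci-flat metrics.
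\end{rem}

The overall scheme of the proof is due to Bru\`e, Naber and Semola \cite{BNS7}. One arranges $d$ copies of the previous stage around an axis, so that a screw motion becomes a $d$-th root of the previous generator. Then one removes the rotational part of the screw motion at a larger scale. Topologically we use the solenoid version of this scheme, for which see \cite{SS,WY}. Gaining Ricci positivity from a factor of large dimension goes back to Wei \cite{We}, following Nabonnand \cite{Na}. Our description of metrics through a moment map is a form of the constructions of Calabi \cite{Ca} and Pedersen and Poon \cite{PP}.

Two ingredients make the scheme work with K\"ahler potentials. The first is a potential for which an arbitrary finite sum of translates still gives positive Ricci curvature, in a fixed dimension (Proposition \ref{model}). The second is a Ricci-positive interpolation between a metric and its image under the automorphism $(\zeta,t)\mapsto(\zeta,Ce^{-\theta\zeta}t)$ (Proposition \ref{twist}). Copying needs a flat $t$-plane, while the interpolation needs a cigar. Proposition \ref{open} leads from the cigar back to the plane.

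\section{K\"ahler metrics with unitary symmetry}

Let $b=(\zeta,t)\in\CC^2$ and $x=\zeta+\bar\zeta$. We regard a function $f(b,p)$, $p\ge0$, also as a function of $(\zeta,t,w)\in\CC^3$ by putting $p=|w|^2$. Then $\partial f$ and $Lf$ denote its $(1,0)$-differential and its complex Hessian on $\CC^3$. Real $(1,1)$-forms are identified with Hermitian forms. For Hermitian forms, $|P|\le G$ means $-G\le P\le G$. The sign $\asymp$ means comparability up to constant factors. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{defn}
Let $m\geq1$ be an integer. A {\it profile} is a smooth real function $v(b,p)$ on $\CC^2\times[0,\infty)$. Let $g$ be its complex Hessian in $b$ at fixed $p$, and put
\[
k=-v_p,\qquad A=1+pk_p,\qquad \cD f=Lf-\frac{pf_p}{A}\,Lk,\qquad
\cR(v)=\cD\,(mk+\log A-\log\det g).
\]
The profile is {\it positive} if $A>0$, $g>0$ and $\cR(v)>0$ everywhere.
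\end{defn}

Note that $\cD k=Lk/A$ and $\cD\,\Phi(f)=\Phi'(f)\cD f+\Phi''(f)|\partial f|^2$.

\begin{prop}\label{ansatz}
Let $v$ be a positive profile such that $pe^k\to\infty$ as $p\to\infty$ for each $b$. Define $p$ on $\CC^2\times\CC^m\ni(b,y)$ by $|y|^2=pe^{k(b,p)}$. Then $U=v+pk+p$ is the potential of a K\"ahler metric $\omega_v$ of positive Ricci curvature. For $y\ne0$,
\begin{equation}\label{omega}
\omega_v=g+\frac Ap\,|\partial p|^2+p\,\omega_{FS},
\end{equation}
where $\omega_{FS}$ is the complex Hessian of $\log|y|^2$ and $\partial p$ is taken on $\CC^2\times\CC^m$.
\end{prop}

\begin{proof}
The function $p$ is smooth because $(pe^k)_p=Ae^k>0$. We have
\[
dU=d_bv+p\,d\log|y|^2,\qquad d\log|y|^2=A\,dp/p+d_bk .
\]
These identities give \eqref{omega}. At $y=0$ we have $\omega_v=g+e^{-k}|dy|^2$. Thus $\omega_v>0$, and its determinant in the coordinates $(b,y)$ is
\[
\det g\cdot\frac pA\cdot p^{m-1}|y|^{-2m}=\det g\cdot A^{-1}e^{-mk}.
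\]
So the Ricci form is the complex Hessian of $F=mk+\log A-\log\det g$.

Restrict to a slice $\CC^2\times\CC y_0$. By the chain rule, the complex Hessian of $f(b,p)$ on the slice is $Lf+pf_p\,\partial\bar\partial\log p$, where $dw/w$ is replaced by $\partial p/p$ in $Lf$. The function $\log p+k=\log|y|^2$ is pluriharmonic there, so $A\,\partial\bar\partial\log p=-Lk$. Hence the Hessian of $f$ is $\cD f$. This also holds at $y=0$, with $|dw|^2=e^{-k}|dy|^2$. Therefore $F$ is strictly plurisubharmonic on every slice. In particular, it is radial and strictly subharmonic on each line $\{b\}\times\CC y_0$, so $\partial F/\partial|y|^2>0$. By $U(m)$-invariance, the full Hessian of $F$ is the direct sum of its Hessian on the slice and of $(\partial F/\partial|y|^2)|dy|^2$ on $y_0^\perp$.
\end{proof}

\begin{rem}\label{gauge}
The construction is invariant under automorphisms of $\CC^2$. If $f_0,f_1$ are holomorphic functions of $b$, then adding $\Re f_0+p\Re f_1$ to $v$ preserves positivity. It changes $\omega_v$ only by the automorphism $y\mapsto e^{-f_1/2}y$.
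\end{rem}

Given a positive Hermitian form $G$ on $\CC^3$, we use the pointwise norm
\[
\|f\|=|f|+|pf_p|+|\partial f|_G+|Lf|_G .
\]
It satisfies $\|f_1f_2\|\le C\|f_1\|\|f_2\|$. If $f>0$ and $\|f\|\le Cf$, then $\|1/f\|\le C'/f$. If $\|f\|\le1/2$, then $\|\log(1+f)\|\le C\|f\|$.

\section{Models}

All constants in this section are absolute. Give the variables $x\in\mathbb R$, $\tau\ge0$, $p\ge0$ the weights $6$, $20$, $1$, and put
\[
s=(x^{10}+\tau^3+p^{60})^{1/60},\qquad u=p/s\in[0,1],\qquad \kappa=21/2,
\]
\[
K(x,\tau,p)=s^\kappa+\varepsilon\,(x^2s^{\kappa-12}+\tau s^{\kappa-20}).
\]
The function $K$ is homogeneous of degree $\kappa$. Where $s>0$ it is a smooth function of $(x^2,\tau,p^{60})$.

\begin{lemma}\label{K}
Write $\tau=r^2$, $r=z+\bar z$ and $p^{60}=|Y|^2$. For small $\varepsilon>0$ the complex Hessian of $K$ in $(\zeta,z,Y)$ is positive definite where $s>0$. Consequently $K_\tau>0$ and $pK_p\asymp s^\kappa u^{60}$.
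\end{lemma}

\begin{proof}
The function $s^\kappa$ is the $\ell^{60/\kappa}$-norm of the vector $(|x|^{\kappa/6},|r|^{\kappa/10},|Y|^{\kappa/30})$. Since $\kappa>10$, each entry is strictly subharmonic in its own complex variable wherever it is nonzero. The norm is convex and increasing. So the Hessian of $s^\kappa$ is positive definite in those of the variables $x,r,Y$ which do not vanish.

By symmetry, a vanishing variable has no off-diagonal entries. Its diagonal entry is positive for $Y$ and zero for $x$ or $r$. Thus the Hessian of $s^\kappa$ is nonnegative. On its kernel the Hessian of $x^2s^{\kappa-12}+r^2s^{\kappa-20}$ is diagonal with positive entries. Compactness of $\{s=1\}$ in the variables $(x,r,Y)$ and homogeneity give the first assertion. Since $K$ is even in $r$ and radial in $Y$, it follows that $K_\tau>0$ and $\partial K/\partial|Y|^2>0$.
\end{proof}

Fix such an $\varepsilon$ and define
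\[
V(x,\tau,p)=\int_p^\infty\big(K(x,\tau,a)-a^\kappa\big)\,da-\frac{p^{\kappa+1}}{\kappa+1}.
\]
For bounded $(x,\tau)$, the integrand and its derivatives in $x,\tau$ are $O(a^{\kappa-12})=O(a^{-3/2})$ at infinity. Hence $V_p=-K$, and $V$ is smooth where $s>0$ and homogeneous of degree $\kappa+1$. By Lemma \ref{K}, $V_\tau>0$ and the Hessian of $V$ in $(x,r)$ is positive definite.

For $\tau$ we substitute the potential of a surface. Put $\jt^2=1+|t|^2$ and $Q=\log\jt^2$. For $c>0$, $0\le\beta\le1$ and $0\le\nu\le1/4$, consider the metric $\lambda|dt|^2$ with
\begin{equation}\label{surf}
\lambda=c\,e^{-\beta^2\varphi},\qquad \varphi=(1-\nu)Q-\nu\log(1+Q).
\end{equation}
For $\beta=0$ it is a plane. For $\beta=1$, $\nu=0$ it is the cigar $c|dt|^2/(1+|t|^2)$. From
\[
L\varphi=\Big(1-\nu-\frac{\nu}{1+Q}+\frac{\nu|t|^2}{(1+Q)^2}\Big)\frac{|dt|^2}{\jt^4}
\]
we obtain
\begin{equation}\label{phi}
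\nu\,|dt|^2\le \jt^2(1+Q)^2L\varphi\le C|dt|^2 .
\end{equation}
In particular, the Ricci form $\Theta=-L\log\lambda$ of the surface is nonnegative.

Let $\tau(t)$ be the radial function with $L\tau=\lambda|dt|^2$ and $\tau(0)=1$. Denote by a prime the derivative in $\xi=\log|t|^2$, and put
\[
q=\tau',\qquad W=\tau''=\lambda|t|^2,\qquad \sigma=W'/W,\qquad h=q^2/W=|\tau_t|^2/\lambda .
\]
The function $\sigma=1-\beta^2\varphi'$ is nonincreasing. It lies in $[\nu,1]$, and it is at least $1/2$ for $\xi\le0$.

\begin{lemma}\label{h}
We have $0\le h\le2\tau$, $0\le h'\le2q$ and $|Lh|\le C\lambda|dt|^2$.
\end{lemma}

\begin{proof}
Since $W$ increases, $(q^2)'\le2(W\tau)'$, and so $h\le2\tau$. Since $\sigma$ is nonincreasing, $W=\int_{-\infty}^\xi\sigma W\ge\sigma q$. With $a=\sigma q/W\in[0,1]$ we compute
\[
h'=(2-a)q,\qquad h''=(2-2a+a^2)W-\sigma'h .
\]
It remains to bound $-\sigma'h\,|dt/t|^2=h\Theta$. For $\xi\le0$ we have $q\le2W$, and hence $q\le(2+\xi)W$ for $\xi\ge0$. So $h\le C(1+Q)^2\lambda|t|^2$, and \eqref{phi} gives $h\Theta\le C\lambda|dt|^2$.
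\end{proof}

Substitute $\tau=\tau(t)$ in $s$, so that $s\ge1$, and put
\[
E_b=s^{-12}|d\zeta|^2+s^{-20}\lambda|dt|^2,\qquad E=E_b+s^{-1}|dw|^2,\qquad E'=E_b+u^{59}s^{-1}|dw|^2 .
\]
For $Y=w^{60}$, the last term of $E'$ is a constant multiple of $s^{-60}|dY|^2$.

Give $h$ the weight $20$. A {\it symbol of degree $a$} is a homogeneous function of degree $a$ in $(x,\tau,h,p)$ which is smooth on $\{s>0,\ 0\le h\le2\tau\}$. By Lemma \ref{h} and the chain rule, it satisfies
\begin{equation}\label{symbol}
|f|+|pf_p|\le Cs^a,\qquad |\partial f|^2\le Cs^{2a}E,\qquad |Lf|\le Cs^aE,
\end{equation}
with $C$ depending only on the symbol. If $f$ is a smooth function of $(x,\tau,p^{60})$, then $E$ can be replaced by $E'$. We also have
\begin{equation}\label{LK}
LK\asymp s^\kappa E',\qquad L_bV\asymp s^{\kappa+1}E_b,
\end{equation}
where $L_b$ is the complex Hessian at fixed $p$.

To see \eqref{LK}, choose a $(1,0)$-form $\alpha$ with $|\alpha|^2=\lambda|dt|^2$ and $\partial\tau=\sqrt h\,\alpha$. The matrix of $LK$ with respect to $d\zeta,\alpha,dY$ is a continuous function of $(x,\tau,h,Y)$. It is the sum of the form of Lemma \ref{K}, with $\partial\sqrt\tau$ in place of $dz$, and of $K_\tau(1-h/2\tau)|\alpha|^2$. Hence it is positive definite for $0\le h\le2\tau$, including $h=\tau=0$. Now use compactness and homogeneity. The argument for $V$ is the same.

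\begin{defn}
A {\it model} is a profile of one of the following forms, where $N\ge1$ is an integer:
\begin{enumerate}
\item[(I)] $v=-p^2/2+NV(x,\tau(t),p)$, with $\tau$ the potential of a surface \eqref{surf};
\item[(II)] $v=-p^2/2+\sum_{j=1}^NV(x,1+|t-t_j|^2,p)$, with arbitrary centers $t_j\in\CC$. Here we put $\lambda=1$ and $\Theta=0$.
\end{enumerate}
The model (I) with $\tau=1+|t|^2$ is the {\it plane model} $v_N$. A model (I) with $\beta=1$, $\nu=0$ is a {\it cigar model}. For any model put $H=Lk$ and $D=\det g/\lambda$.
\end{defn}

\begin{prop}\label{model}
There is an absolute constant $C$ such that every model satisfies $g>0$, $A\ge1+p$ and, with $G=H/A$,
\begin{equation}\label{AD}
E\le CG,\qquad\|A\|\le CA,\qquad\|D\|\le CD .
\end{equation}
In case {\rm(II)} the form $E$ refers to the nearest center. Consequently there is an absolute $m_0$ such that for $m\ge m_0$
\begin{equation}\label{pos}
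L\log\frac AD+\Big(m-p\,\partial_p\log\frac AD\Big)\frac HA\ \ge\ \frac HA ,
\end{equation}
and every model is positive, with $\cR(v)\ge H/A+\Theta$.
\end{prop}

\begin{proof}
Mark the quantities of the $j$-th summand by the index $j$; in case (I) the $N$ summands coincide. Put $s=\min s_j$ and $A_j=p\,\partial_pK_j\asymp s_j^\kappa u_j^{60}$. By \eqref{LK},
\[
g=\sum g_j>0,\qquad A=1+p+\sum A_j,\qquad H\asymp|dw|^2+\sum s_j^\kappa E_j' .
\]
Since $p\le s\le s_j$, we have $u_j\le s/s_j$. This gives $u_j^{60}E\le E_j'$. Also $(1+p)E\le2sE\le CH$. Summing, we get $AE\le CH$.

The function $A_j$ is $|Y|^2$ times a positive symbol of degree $\kappa-60$ which is smooth in $p^{60}$. Hence
\[
|p\,\partial_pA_j|\le CA_j,\qquad|\partial A_j|^2\le CA_js_j^\kappa E_j',\qquad|LA_j|\le Cs_j^\kappa E_j' .
\]
Moreover $|\partial p|^2=p|dw|^2$ and $Lp=|dw|^2$. Summation and the Cauchy--Schwarz inequality give $|pA_p|\le CA$, $|\partial A|^2\le CAH$ and $|LA|\le CH$. This is the bound on $\|A\|$.

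In case (I), $D/N^2=V_{xx}(V_\tau+hV_{\tau\tau})-hV_{x\tau}^2$ is a positive symbol, and \eqref{symbol} applies. In case (II), freeze $s$ at the given point and consider the vector fields $s^6\partial_x$, $s^{10}\partial_{\Re t}$, $s^{10}\partial_{\Im t}$, $s\,\partial_p$. By homogeneity, \eqref{LK} and $s\le s_j$, the first and second derivatives of the matrix $g_j$ along these fields lie between $-Cg_j$ and $Cg_j$. The same then holds for $g$. So the corresponding derivatives of $\log\det g$ are bounded. In both cases $\|D\|\le CD$.

Inequality \eqref{pos} follows from \eqref{AD} for large $m$. Its left side equals $\cR(v)-\Theta$.
\end{proof}

From now on $m\ge m_0$ is fixed. We call a subset of $\CC^2\times[0,\infty)$ {\it bounded} if $x$, $t$ and $p$ are bounded on it; no bound on $\Im\zeta$ is required. A profile {\it ends in} $v_0$ if it equals $v_0$ outside a bounded set. It is {\it $\ell$-periodic} if it is invariant under $\zeta\mapsto\zeta+i\ell$.

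\begin{lemma}\label{complete}
If a positive $\ell$-periodic profile $v$ ends in a plane model, then $\omega_v$ is complete.
\end{lemma}

\begin{proof}
The function $\log s$ is proper on $(\CC/i\ell\ZZ)\times\CC\times\CC^m$. Outside a compact set, \eqref{omega}, \eqref{LK} and $A\ge p$ give $|\partial\log s|^2\le C(E_b+s^{-2}|\partial p|^2)\le C\omega_v$.
\end{proof}

\section{Perturbations of models}

From here on, constants may depend on $m$, $N$, $c$, $\nu$ and the centers.

Let $v_0,v_1$ be positive profiles and let $\Omega$ be a bounded open set. A {\it transition from $v_0$ to $v_1$ outside $\Omega$} is a positive profile $\wt v$ which equals $v_0$ on $\Omega$ and ends in $v_1$. If $v$ is a positive profile and $v-v_0$ is supported in $\Omega$, then $v+\wt v-v_0$ is positive, equals $v$ on $\Omega$ and ends in $v_1$. Thus transitions can be attached one after another.

\begin{lemma}\label{limit}
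Let $v^{(i)}$ and $v$ be positive profiles independent of $\Im\zeta$, with $v^{(i)}\to v$ in $C^\infty$ on bounded sets. Given $\Omega$, for all large $i$ there is a transition from $v$ to $v^{(i)}$ outside $\Omega$. It equals $v^{(i)}$ outside a bounded set independent of $i$.
\end{lemma}

\begin{proof}
Take $\chi_0v+(1-\chi_0)v^{(i)}$, where $\chi_0(x,|t|^2,p)$ is a fixed cutoff function equal to $1$ on $\Omega$. Positivity is an open condition on compact sets of $(x,t,p)$.
\end{proof}

For the other transitions we need a quantitative statement. The quantities of a profile $\wt v$ are marked by tildes.

\begin{lemma}\label{pert}
Let $A,D$ be positive functions and let $H,G$ be positive forms with $H/A\le G$. Suppose that at some point $\|A\|\le C_0A$, $\|D\|\le C_0D$, and \eqref{pos} holds with $H/(2A)$ on the right. Let $\wt v$ be a profile with $\det\wt g=\wt\lambda\wt D$, $\wt\lambda>0$, such that at this point
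\begin{equation}\label{small}
|L\wt k-H|\le\delta AG,\qquad\|\wt A-A\|\le\delta A,\qquad\|\wt D-D\|\le\delta D .
\end{equation}
If $\delta$ is small in terms of $C_0$, then, with $C=C(C_0,m)$,
\[
\cR(\wt v)\ge\frac H{2A}-C\delta G+\wt\cD(-\log\wt\lambda),\qquad |\wt\cD f|\le C\|f\|G\quad\text{for all }f .
\]
\end{lemma}

\begin{proof}
We have $\|\log(\wt A/A)\|+\|\log(\wt D/D)\|\le C\delta$ and $|L\wt k/\wt A-H/A|\le C\delta G$. The form $\cR(\wt v)-\wt\cD(-\log\wt\lambda)$ is the left side of \eqref{pos} with $\wt A,\wt D,L\wt k$ in place of $A,D,H$.
\end{proof}

In each application $\wt v_{xx}$ is close in ratio to its model value. Then $\wt D>0$ implies $\wt g>0$.

For a model (I) we have $A\asymp1+p+s^\kappa u^{60}$ and $H\asymp|dw|^2+s^\kappa E'$. With $G=H/A$,
\begin{equation}\label{u}
\|s^\kappa u^{60}\|\le CA,\qquad\|s^\kappa u^{59}\|\le Cs^{1/5}A .
\end{equation}
Indeed, $f=s^\kappa u^j$ satisfies $|pf_p|\le Cf$ and $|\partial f|^2/f,\ |Lf|\le Cf\,(E+|dw|^2/p)$. For $j=60$ we have $f\le CA$ and $f|dw|^2/p\le CH$. For $j=59$ the same holds with the extra factor $s^{1/5}$, because
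\[
f=s^{\kappa/60}(s^\kappa u^{60})^{59/60},\qquad f/p=s^{(\kappa-1)/59}(s^{\kappa-1}u^{59})^{58/59}.
\]

Given a point and a number $\rho>0$, write $f=O^*(a)$ if $f$ and all its derivatives in the variables $(x/s^6,\,t/\rho,\,p/s)$ are $O(a)$ at this point. Here $s$ and $\rho$ are frozen, and the constants may depend on the order of the derivative.

\begin{lemma}\label{smooth}
Let $v$ be a model {\rm(I)}, and suppose that $\vartheta=\lambda\rho^2/s^{20}\le C$. Let $\wt v$ and $\wt\lambda$ be independent of $\Im\zeta$, and suppose that
\[
\wt k-k=O^*(\delta\vartheta s^\kappa),\qquad\wt k_p-k_p=u^{59}O^*(\delta\vartheta s^{\kappa-1}),\qquad\wt D/D-1=O^*(\delta\vartheta).
\]
Then \eqref{small} holds with $G=H/A$ and with $C\delta$ in place of $\delta$.
\end{lemma}

\begin{proof}
The $t$-part of $E$ is $\vartheta|dt|^2/\rho^2$. So $f=O^*(\vartheta)$ implies $\|f\|\le C$. This proves the third inequality and, by \eqref{u}, the second. Put $f=\wt k-k$. Then $|L_bf|\le C\delta s^\kappa E_b$. The entries of $Lf$ which involve $dw$ are computed from $f_p$ and contain the factor $u^{59}$. Hence $|Lf|\le C\delta s^\kappa E'\le C\delta H$.
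\end{proof}

\begin{cor}\label{far}
Outside any $\Omega$ there is a transition from a model $v^\sharp$ of type {\rm(II)} to the plane model $v_N$. It is independent of $\Im\zeta$ and invariant under the rotations of $t$ about $0$ which preserve $v^\sharp$.
\end{cor}

\begin{proof}
Put
\begin{equation}\label{shat}
\hat s=\big((x^{10}+\tau^3)^2+p^{120}\big)^{1/120}\asymp s
\end{equation}
with $\tau=1+|t|^2$, and take $\wt v=v_N+\chi(\hat s/T)(v^\sharp-v_N)$. On $\{T\le\hat s\le2T\}$ use $\rho=s^{10}$, so that $\vartheta=1$. There
\[
v^\sharp-v_N=O^*(T^{-10}s^{\kappa+1}),\qquad (v^\sharp-v_N)_{pp}=u^{59}O^*(T^{-10}s^{\kappa-1}).
\]
The $p$-derivative of the cutoff function contains the factor $u^{119}$. So Lemmas \ref{smooth} and \ref{pert} apply with $\wt\lambda=1$ and $\delta=T^{-10}$, and $\wt v$ is positive for large $T$.
\end{proof}

\section{Flattening the surface}

\begin{prop}\label{open}
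Fix $N$, $c$ and $\nu>0$. Outside any $\Omega$ there is a transition from the model {\rm(I)} with $\beta=1$ to the model {\rm(I)} with $\beta=0$. It depends only on $(x,|t|,p)$.
\end{prop}

\begin{proof}
Write $\lambda_\beta,\tau_\beta$ for the data \eqref{surf}, and use $\rho=\jt$. All constants below are independent of $\beta$ and $T$. Since $\nu W\le W'\le W$, we have $W\le\tau_\beta-1\le W/\nu^2$. Hence
\[
\tau_\beta\asymp\lambda_\beta\jt^2\ge C^{-1}\jt^{2\nu}.
\]
Differentiating \eqref{surf} in $\beta$ and integrating twice in $\xi$, we get
\begin{equation}\label{dbeta}
\partial_\beta^j\tau_\beta=O^*\big((1+Q)^j\tau_\beta\big).
\end{equation}

We first make one small step. Let $T$ be large, and let $\beta_0,\beta_1\in[0,1]$ satisfy $0\le\beta_0-\beta_1\le\delta/\log T$. Let $v$ be the model with parameter $\beta_0$, and define $\hat s$ by \eqref{shat} with $\tau=\tau_{\beta_0}$. Put
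\[
\beta=\beta_1+(\beta_0-\beta_1)\chi(\hat s/T),\qquad \wt\tau=\tau_\beta,\qquad\wt\lambda=\lambda_\beta,\qquad\wt v=-p^2/2+NV(x,\wt\tau,p).
\]
Only the region $T\le\hat s\le2T$ has to be checked. There $Q\le C\log T$ and $\vartheta\asymp\tau/s^{20}$. We have $\beta-\beta_0=O^*(\delta/\log T)$. The $t$-derivatives of $\beta$ have an additional factor $\vartheta$, since $\hat s$ depends on $t$ only through $\tau$. The derivative $\beta_p$ has an additional factor $u^{119}$. Thus \eqref{dbeta} gives
\begin{gather*}
\wt\tau-\tau=O^*(\delta\vartheta s^{20}),\qquad\wt\tau_p=u^{119}O^*(\delta\vartheta s^{19}),\qquad\wt\lambda/\lambda=1+O^*(\delta),\\
\wt\tau_{t\bar t}/\wt\lambda=1+O^*(\delta\vartheta),\qquad|\wt\tau_t|^2/\wt\lambda=h+O^*(\delta\vartheta s^{20}).
\end{gather*}
Since $\wt k=p+NK(x,\wt\tau,p)-NV_\tau(x,\wt\tau,p)\wt\tau_p$, the first two hypotheses of Lemma \ref{smooth} hold.

For the third, write $\wt D=\wt v_{xx}\,\wt v_{t\bar t}/\wt\lambda-|\wt v_{xt}|^2/\wt\lambda$. The estimates above give
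\[
\wt v_{xx}-v_{xx}=O^*(\delta\vartheta s^{\kappa-11}),\qquad
\wt v_{t\bar t}/\wt\lambda-v_{t\bar t}/\lambda=O^*(\delta\vartheta s^{\kappa-19}).
\]
Also $v_{xt}=O^*(\vartheta s^{\kappa-5}/\rho)$, and $\wt v_{xt}-v_{xt}$ obeys the same bound multiplied by $\delta$. As $\lambda\rho^2=\vartheta s^{20}$, we get $|\wt v_{xt}|^2/\wt\lambda-|v_{xt}|^2/\lambda=O^*(\delta\vartheta s^{2\kappa-30})$. Since $D\asymp s^{2\kappa-30}$, the third hypothesis holds too. By Lemma \ref{pert},
\[
\cR(\wt v)\ge(1/2-C\delta)\,G+\wt\cD(\beta^2\varphi),\qquad G=H/A .
\]

We have $p\,\partial_p(\beta^2\varphi)=O(\delta)$ and
\[
L(\beta^2\varphi)=\beta^2L\varphi+4\beta\Re(\partial\beta\,\overline{\partial\varphi})+\varphi L(\beta^2),\qquad|\varphi L(\beta^2)|\le C\delta E .
\]
The lower bound in \eqref{phi} gives $|\partial\varphi|^2\le C(\log T)^2L\varphi$. So the middle term is at least
\[
-\beta^2L\varphi-C(\log T)^2|\partial\beta|^2\ge-\beta^2L\varphi-C\delta^2E .
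\]
Hence $\wt\cD(\beta^2\varphi)\ge-C\delta G$. Thus $\wt v$ is positive for a small $\delta>0$ independent of $T$ and $\beta_0$.

For small $\delta$ we also have $\tau_{\beta_1}\le2\tau_{\beta_0}$ on $\{\hat s\le2T\}$. So the next step can be made with $8T$ in place of $T$, without meeting the region already changed. Start with $T$ so large that $\Omega\subset\{\hat s<T\}$. The series $\sum_j\delta/\log(8^jT)$ diverges, so finitely many steps lead from $\beta=1$ to $\beta=0$.
\end{proof}

\section{Twisting}

\begin{prop}\label{twist}
Let $v$ be a cigar model and let $\theta\in\mathbb R$. Outside any $\Omega$ there is a transition from $v$ to $v(\zeta,\,C_1e^{-\theta\zeta}t,\,p)$ for some $C_1>0$. It depends only on $(x,|t|,p)$.
\end{prop}

We shall replace $\xi$ by $\xi-\psi$, where $\psi$ changes from $0$ to $\theta x-\mathrm{const}$. At the tip of the cigar this adds the Hessian of $\psi$ to the Ricci form. So $\psi$ must be almost plurisubharmonic there. The function $k$ grows much faster than $|x|$, and yet its Hessian $\cD k=H/A$ is bounded by the Ricci form. We therefore take for $\psi$ a regularized maximum of a small negative multiple of $k$ and of $\theta x-\mathrm{const}$.

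\begin{proof}
For the cigar,
\[
\sigma=\frac1{1+e^\xi},\quad W=c(1-\sigma),\quad q=c\log(1+e^\xi),\quad\tau\asymp1+\xi_+^2,\quad\Theta=\sigma(1-\sigma)|dt/t|^2 ,
\]
where $\xi_+=\max(\xi,0)$.

\medskip
{\it Step 1. The function $\psi$.} Give $\xi$ the weight $10$. Put $s_0=s(x,0,p)$ and
\[
\hat k=K\big(x,\ \xi^2(1-\chi(\xi/s_0^{10})),\ p\big),
\]
extended by continuity to $s_0=0$. This function is homogeneous of degree $\kappa$ and comparable to $s(x,\xi_+^2,p)^\kappa$. It is smooth in $(x,\xi,p^{60})$ where it is positive, and it equals $K(x,0,p)$ for $\xi\le s_0^{10}$. Its sublevel sets are bounded.

Choose $z_0\ge1$ with $\hat k<z_0$ on $\Omega$. Let $\Phi$ be a smooth convex function with $\Phi(z)=0$ for $z\le1$ and $\Phi(z)=z-2$ for $z\ge3$. For a large parameter $T$ put $\Lambda=T^{-4}$ and
\[
\psi=-\Lambda\hat k\,\big(1-\chi(\hat k/z_0)\big)+T^{13/2}\,\Phi\big(T^{-13/2}(\Lambda\hat k+\theta x)\big),
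\]
\[
\eta=\xi-\psi,\qquad\wt v=-p^2/2+NV(x,\tau(\eta),p).
\]
Here $\tau$ is regarded as a function of the logarithmic variable. The profile $\wt v$ is smooth at $t=0$, since $\tau(\eta)$ is a smooth function of $e^\eta=|t|^2e^{-\psi}$.

As $|x|\le C\hat k^{6/\kappa}$, the argument of $\Phi$ equals $\hat k/T^\kappa+O\big(T^{-1/2}(\hat k/T^\kappa)^{6/\kappa}\big)$. So for large $T$ the $\Phi$-term vanishes where $\hat k\le T^\kappa/2$, and $\psi=\theta x-2T^{13/2}$ where $\hat k\ge4T^\kappa$. Hence $\wt v=v$ on $\Omega$, and $\wt v$ ends as required, with $\log C_1=T^{13/2}$. On $\{\hat k\le2z_0\}$ we have $\psi\to0$ in $C^\infty$ as $T\to\infty$. It remains to prove positivity in the region
\[
2z_0\le\hat k\le4T^\kappa .
\]
The constants below do not depend on $T$. We compute at $t\ne0$; the estimates extend to $t=0$ by continuity.

\medskip
{\it Step 2. Reference quantities.} From now on $\tau,q,W,\sigma,h,s,u,k,A,D$ denote the functions of the model evaluated at $(x,\eta,p)$. Likewise $E,E',H,\Theta$ denote its forms at $(x,\eta,p)$, with $dt/t$ replaced by $\partial\eta$. The norm $\|\cdot\|$ is taken with respect to
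\[
G=H/A+\Theta .
\]
The operators $\partial$, $L$ and $p\,\partial_p$ still refer to the coordinates $(\zeta,t,w)$.

Since $|\psi|\le C\Lambda\hat k\le CT^{-7/2}\hat k^{10/\kappa}$, we have $s^\kappa\asymp\hat k$. In particular $s\le CT$. Put $\Psi=\Lambda s^\kappa$ and $\mu=\Psi/s^{10}$. Then
\begin{equation}\label{sizes}
\Psi\le CT^{13/2},\qquad\mu=\Lambda s^{1/2}\le CT^{-7/2},\qquad\mu^2(1+\Psi)\le CT^{-1/2}.
\end{equation}
All derivatives of $\psi$ in the variables $(x/s^6,\ \xi/s^{10},\ p^{60}/s^{60})$ are $O(\Psi)$.

We cover our region by the {\it inner part} $\xi<s_0^{10}$ and the {\it outer part} $\xi>s_0^{10}/2$. In the inner part $\psi$ does not depend on $\xi$. In the outer part $\eta\asymp s^{10}$, so $W\asymp1$ and $\sigma\le\exp(-s^{10}/C)$. There the identity $dt/t=\partial\eta+\partial\psi$ and the smallness of $\mu$ give $s^{-20}|dt/t|^2\le CE'$. Hence in both parts
\begin{equation}\label{psi}
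|\psi|+|p\psi_p|\le C\Psi,\qquad|\partial\psi|^2\le C\Psi^2E',\qquad|L\psi|\le C\Psi E' .
\end{equation}
The same bounds hold for the scaled derivatives of $\psi$.

For a function $f(x,\eta,p)$, the form $\partial f$ is given by its model expression. The quantities $Lf$ and $p\,\partial_pf$ differ from their model expressions by $-f_\eta L\psi$ and $-f_\eta\,p\psi_p$. For a symbol of degree $a$, Lemma \ref{h} gives $|f_\eta|\le Cs^{a-20}q\le Cs^{a-10}$. Similarly $|A_\eta|\le Cs^{-10}A$. By \eqref{psi} these corrections have relative size $O(\mu)$. So \eqref{symbol}, \eqref{AD} and \eqref{u} remain valid, \eqref{pos} holds with $H/(2A)$ on the right, and
\begin{equation}\label{kH}
|Lk-H|\le C\mu H .
\end{equation}
Next we use the identities
\[
L\tau=W|\partial\eta|^2-qL\psi,\qquad Lq=c\,\Theta-WL\psi,\qquad LW=c(2\sigma-1)\Theta-\sigma WL\psi .
\]
Together with $\sigma(\tau+q)\le C$ and $\sigma q^2\le C(1-\sigma)$, they give
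\begin{equation}\label{qW}
\|q\|\le Cs^{10},\qquad\|W\|\le C(1+\Psi),\qquad\sigma\|\tau\|+\sigma\|q\|\le C(1+\Psi).
\end{equation}

\medskip
{\it Step 3. Verification of \eqref{small}.} Let $B=V_\tau+hV_{\tau\tau}$, a symbol of degree $\kappa-19$. Differentiation in $p$ gives
\begin{align*}
\wt k-k&=NV_\tau q\,\psi_p,\\
\wt A-A&=Np\,\big(-2K_\tau q\,\psi_p+V_\tau q\,\psi_{pp}-BW\psi_p^2\big).
\end{align*}
Each of $\psi_p$ and $p\psi_{pp}$ is $u^{59}$ times a function of norm $O(\Psi/s)$. By \eqref{qW}, both right sides are $s^\kappa u^{59}$ times a function of norm $O(\mu+\mu^2(1+\Psi))$. So \eqref{u} and \eqref{sizes} yield
\begin{equation}\label{kA}
\|\wt k-k\|+\|\wt A-A\|\le CT^{1/5-1/2}A .
\end{equation}

Put $\wt\lambda=W/|t|^2$. Then $\wt D=(\wt v_{xx}\wt v_{\xi\xi}-\wt v_{x\xi}^2)/W$, where
\begin{align*}
\wt v_{xx}/N&=V_{xx}-2V_{x\tau}q\psi_x+BW\psi_x^2-V_\tau q\psi_{xx},\\
\wt v_{x\xi}/N&=(V_{x\tau}q-BW\psi_x)(1-\psi_\xi)-V_\tau q\psi_{x\xi},\\
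\wt v_{\xi\xi}/N&=BW(1-\psi_\xi)^2-V_\tau q\psi_{\xi\xi}.
\end{align*}
In the inner part this reduces to $\wt D=D-N^2BV_\tau q\psi_{xx}$. In the outer part $\|W\|+\|1/W\|\le C$, because $\sigma\Psi\le C$. There the terms containing $\psi$ in the three lines have norms $O(\mu s^{\kappa-11})$, $O(\mu s^{\kappa-15})$ and $O(\mu s^{\kappa-19})$ respectively. Since $D\asymp s^{2\kappa-30}$, in both parts
\[
\|\wt D-D\|\le C\mu D .
\]
Together with \eqref{kH} and \eqref{kA}, this proves \eqref{small} with $\delta=CT^{-3/10}$.

\medskip
{\it Step 4. The contribution of the tip.} We have $-\log\wt\lambda=\psi+\log(1+e^\eta)-\log c$ and $\wt\cD\eta=-\wt\cD\psi$. Hence $\wt\cD(-\log\wt\lambda)=\Theta+\sigma\wt\cD\psi$, and Lemma \ref{pert} gives
\begin{equation}\label{last}
\cR(\wt v)\ge\big(1/2-CT^{-3/10}\big)G+\sigma\,\wt\cD\psi .
\end{equation}
In the outer part, $\sigma|\wt\cD\psi|\le C\sigma\Psi G\le C\Lambda G$.

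In the inner part we use $\wt\cD x=0$, $\Phi''\ge0$ and $0\le\Phi'\le1$. They give
\[
\wt\cD\psi\ge-\Lambda(1-\Phi')\,\wt\cD\hat k .
\]
Here $\hat k=K(x,0,p)$ and $s\asymp s_0$. So we can write
\[
N\hat k=\wt k-p-\tau f_1-qf_2,\qquad f_1=N\int_0^1K_\tau(x,a\tau,p)\,da,\qquad f_2=NV_\tau\psi_p ,
\]
with $\|f_1\|\le Cs^{\kappa-20}$ and $\|f_2\|\le Cs^{\kappa-20}\Psi=C\Lambda s$. Moreover $|\wt\cD\wt k|=|L\wt k|/\wt A\le CG$ and $\|p\|\le Cs$. By \eqref{qW} and \eqref{sizes},
\[
\Lambda\sigma|\wt\cD\hat k|\le C\Lambda\big(s+(1+\Psi)(s^{\kappa-20}+\Lambda s)\big)G
\le C\big(\Lambda s+\mu^2(1+\Psi)\big)G\le CT^{-1/2}G .
\]
Thus \eqref{last} gives $\cR(\wt v)\ge G/4$ in both parts for large $T$. The form $G$ stays positive definite at $t=0$, where $W|\partial\eta|^2=ce^{-\psi}|dt|^2$.
\end{proof}

\section{The main result}

Call a profile {\it $\ell$-admissible} if it is positive, is $\ell$-periodic and ends in a plane model. By Proposition \ref{ansatz} and Lemma \ref{complete}, it defines a complete K\"ahler metric of positive Ricci curvature on $\CC^n$, $n=m+2$. Denote by $S_a$ the translation $(\zeta,t,y)\mapsto(\zeta+ia,t,y)$. A {\it box} is a set of the form $\{|x|<R,\ |t|<R,\ |y|<R\}\subset\CC^n$.

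\begin{prop}\label{root}
Let $v$ be $\ell$-admissible, let $U$ be a box and let $d\ge2$ be an integer. There are an $(\ell/d)$-admissible profile $v'$ and an automorphism $J$ of $\CC^n$ such that:
\begin{enumerate}
\item[1)] $J$ preserves $\zeta$ and commutes with $S_\ell$, and $J(U)$ lies in a box;
\item[2)] $J^*\omega_{v'}=\omega_v$ on $U$;
\item[3)] the sets $S_{j\ell/d}\,J(U)$, $0\le j<d$, are pairwise disjoint;
\item[4)] every $S_\ell$-invariant holomorphic function on $J(U)$ is a locally uniform limit of $S_{\ell/d}$-invariant entire functions.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ end in $v_N$. Choose a bounded open set $\Omega$ which contains the support of $v-v_N$ and the values of $(b,p)$ on $U$. Consider the screw motion
\[
\gamma(\zeta,t)=(\zeta+i\ell/d,\ e^{2\pi i/d}t),
\]
acting trivially on $y$. It satisfies $\gamma^d=S_\ell$.

\medskip
{\it Step 1. Copying.} Let $v^\sharp$ be the model (II) with the centers $Ze^{2\pi ij/d}$, $0\le j<d$, each taken $N$ times, where $Z>0$ is large. It is $\gamma$-invariant.

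Consider $v^\sharp(\zeta,t+Z,p)$ on a bounded set as $Z\to\infty$. It is the sum of $v_N$ and of the terms belonging to the other centers, and for each such term $s\to\infty$. Regard the term as a function of $(x^2,t,p)$. It has degree $\kappa+1=23/2$. A derivative in $x^2$ lowers the degree by $12$, and a derivative in $t$ lowers it by $10$. Derivatives of order at least two in $p$ are $O(s^{\kappa-60})$ for bounded $p$, since $K$ is a smooth function of $p^{60}$. So all derivatives tend to zero, except possibly those which have order zero in $x^2$ and order at most one in each of $t$ and $p$. Subtracting the corresponding Taylor terms, we find complex affine functions $f_0(t),f_1(t)$, depending on $Z$, such that
\[
v^\sharp(\zeta,t+Z,p)-\Re f_0-p\Re f_1\longrightarrow v_N\quad\text{in $C^\infty$ on bounded sets}.
\]

By Lemma \ref{limit} and Remark \ref{gauge}, for large $Z$ there is an $\ell$-periodic function $f$ such that $v^\sharp+f$ is positive and
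\[
(v^\sharp+f)(\zeta,t+Z,p)=v+\Re f_0+p\Re f_1\quad\text{on }\Omega .
\]
The support of $f$ is bounded, and it lies over a disc centered at $t=Z$ whose radius does not depend on $Z$. We take this radius larger than that of the box $U$. For large $Z$ the $d$ rotated discs have disjoint closures. Then
\[
v^\sharp+\sum_{j=0}^{d-1}f\circ\gamma^j
\]
is a positive $\gamma$-invariant profile which ends in $v^\sharp$. The map $J_1(\zeta,t,y)=(\zeta,\,t+Z,\,e^{-f_1(t)/2}y)$ takes $\omega_v$ to the metric of this profile isometrically on $U$. The sets $\gamma^jJ_1(U)$ lie over the $d$ disjoint discs.

\medskip
{\it Step 2. Removing the rotation.} We attach the following transitions, each outside a bounded set containing everything constructed before.
\begin{enumerate}
\item[a)] By Corollary \ref{far}, pass from $v^\sharp$ to the plane model $v_{Nd}$.
\item[b)] The metrics $c|dt|^2/(c+|t|^2)$ converge to $|dt|^2$ as $c\to\infty$. They are cigars in the coordinate $t/\sqrt c$. By Lemma \ref{limit}, pass to a cigar model in this coordinate.
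\item[c)] By Proposition \ref{twist} with $\theta=2\pi/\ell$, pass to a cigar model in the coordinates $(\zeta,t')$, where $t'=\mathrm{const}\cdot e^{-2\pi\zeta/\ell}\,t$. This change of coordinates preserves the class of bounded sets.
\item[d)] By Lemma \ref{limit}, pass to a model (I) with $\beta=1$ and a small $\nu>0$.
\item[e)] By Proposition \ref{open}, pass to $\beta=0$. After multiplying $t'$ by a constant, this is the plane model $v_{Nd}$ in the coordinates $(\zeta,t')$.
\end{enumerate}
All these transitions are $\gamma$-invariant. The function $t'$ is also $\gamma$-invariant, so $\gamma=S_{\ell/d}$ in the coordinates $(\zeta,t',y)$. Hence the resulting profile $v'$, written in these coordinates, is $(\ell/d)$-admissible. Let $J$ be $J_1$ followed by the change of coordinates $t\mapsto t'$. Then 1)--3) hold.

\medskip
{\it Step 3. Approximation.} Take an $S_\ell$-invariant holomorphic function on $J_1(U)$, and extend it $\gamma$-invariantly to $\bigcup_j\gamma^jJ_1(U)$. Expand it in a power series in $y$ and a Laurent series in $e^{2\pi\zeta/\ell}$. The coefficients are holomorphic functions of $t$ on $d$ disjoint discs. By Runge's theorem they are locally uniform limits of polynomials. So the function is a locally uniform limit of $S_\ell$-invariant entire functions. Averaging these over $1,\gamma,\dots,\gamma^{d-1}$ gives 4).
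\end{proof}

\begin{proof}[Proof of the Main theorem]
Let $n\ge n_0=m_0+2$. Put $\ell_j=1/j!$ and $\Gamma_j=\ell_j\ZZ$ for $j\geq1$, so that $\bigcup\Gamma_j=\QQ$. Start with the plane model $v_1$, which is $1$-admissible, and apply Proposition \ref{root} successively with $d=2,3,\dots$. Identify all the copies of $\CC^n$ by the maps $J$.

On one space $\CC^n$ we obtain a sequence of global coordinate systems and complete K\"ahler metrics $\omega_j$ of positive Ricci curvature. The group $\Gamma_j$ acts by the translations $S_a$ in the $j$-th coordinates and preserves $\omega_j$. By 1) these actions extend one another. They define an action of $\QQ$ by automorphisms. It is free, since $a\in\QQ$ adds $ia$ to $\zeta$.

At the $j$-th step we choose the box $U_j$ in the $j$-th coordinates. We require it to contain $U_{j-1}$, the Euclidean ball of radius $j$ in the first coordinates, and the closed $\omega_j$-ball of radius $j$ about a fixed point $o$. This is possible by 1) and by completeness of $\omega_j$. The sets $U_j$ exhaust $\CC^n$, and by 2) we have $\omega_i=\omega_j$ on $U_j$ for all $i\ge j$. So the $\omega_j$ stabilize to a K\"ahler metric $\omega$ of positive Ricci curvature. It is $\QQ$-invariant, because $\Gamma_j$ preserves every $\omega_i$ with $i\ge j$. The closed $\omega$-ball of radius $j$ about $o$ coincides with the closed $\omega_j$-ball, which is compact. Hence $\omega$ is complete.

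An element $a\notin\Gamma_j$ lies in $\Gamma_{i+1}\setminus\Gamma_i$ for some $i\ge j$. By 3) it moves $U_i$, and hence $U_j$, off itself. The group $\Gamma_j$ acts properly, and every compact set lies in some $U_j$. So the action of $\QQ$ is properly discontinuous, and $M=\CC^n/\QQ$ has fundamental group $\QQ$.

Finally, $M$ is the increasing union of the open sets $U_j/\Gamma_j$. Each of them is a product of an annulus, a disc and a ball, so it is Stein. By 4), every holomorphic function on one of them is a locally uniform limit of holomorphic functions on the next. An increasing union of Stein manifolds with this approximation property is Stein \cite{St}.
\end{proof}

\begin{cor}
A torsion-free abelian group is the fundamental group of a complete K\"ahler manifold of positive Ricci curvature if and only if it has finite rank.
\end{cor}

\begin{proof}
Such a group of rank at most $r$ embeds in $\QQ^r$. Take the corresponding covering of the product $M^r$. The converse follows from Milnor's growth bound.
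\end{proof}

\end{document}
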